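\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathcal E}}
\def\cS{{\mathcal S}}
\def\eps{\varepsilon}

\begin{document}

\title[Monotone solutions to nonlocal equations in $\R^3$]{Monotone solutions to semilinear \\ nonlocal equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove De Giorgi's conjecture in dimension three for nonlocal operators with rough kernels: a bounded solution of $Lu=f(u)$ in $\R^3$ that increases in one direction is 1D. Here $f$ is any $C^1$ function, and the kernel is any even measurable function comparable to $|z|^{-3-2s}$, with $0<s<1$. Kernels of finite range are covered as well. For $s<\frac12$ and general $f$, the result is new even for the fractional Laplacian. The same argument solves the Bernstein problem for anisotropic nonlocal minimal graphs in $\R^3$.
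\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study bounded solutions of
\begin{equation}\label{pb}
Lu=f(u)\quad\text{in }\R^3,
\end{equation}
where $L$ is an integro-differential operator
\begin{equation}\label{L}
Lu(x)={\rm PV}\int\bigl(u(x)-u(x+z)\bigr)K(z)\,dz.
\end{equation}
The question is whether a solution that is monotone in one direction must depend on a single variable.

For $-\Delta u=u-u^3$ in $\R^n$, $n\le8$, this is the conjecture of De Giorgi. It was proved for $n=2$ by Ghoussoub and Gui \cite{GG} and for $n=3$ by Ambrosio and Cabr\'e \cite{AC}, by means of a Liouville theorem that originates in \cite{BCN}. Alberti, Ambrosio and Cabr\'e \cite{AAC} then showed that in $\R^3$ the nonlinearity can be arbitrary. In higher dimensions the known results require a double-well potential. See \cite{Savin}, the recent solutions of the case $n=4$ in \cite{CFFFS,LLW}, and the proof for $n=8$ announced in \cite{OAI}.

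For the fractional Laplacian $(-\Delta)^s$, the planar case was settled in \cite{CSM,CS,SiV}. In $\R^3$, Cabr\'e and Cinti \cite{CC1,CC2} treated $s\ge\frac12$. Dipierro, Farina and Valdinoci \cite{DFV} treated $s<\frac12$ for bistable nonlinearities, relying on the improvement of flatness of \cite{DSV}. Beyond dimension three we mention Figalli and Serra \cite{FS} for $s=\frac12$. For $s<\frac12$ and double-well potentials, \cite{CCS} reduces the problem to the classification of stable nonlocal minimal cones; see \cite{DSTV,Ts} for the latest results on these cones.

These works use the extension problem for $(-\Delta)^s$, and for $s<\frac12$ the monotonicity formula that comes with it. Neither tool is available for a general kernel. Ros-Oton and Sire \cite{RS} observed that the Liouville method can be run directly on the nonlocal equation, and obtained 1D symmetry in the plane for kernels with compact support. Further planar results are in \cite{HRSV,CSV,Bucur}. In $\R^3$ the problem has, to our knowledge, remained open for general kernels, even when $f(u)=u-u^3$. It has also remained open for $(-\Delta)^s$ with $s<\frac12$ and general $f$.

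In this paper we settle both cases.

\subsection*{Assumptions on the kernel}

We impose no smoothness, homogeneity or rotational symmetry on $K$.
\begin{itemize}
\item[(H1)] $K$ is even and measurable, and for some $\Lambda\ge2$
\[k(|z|)\le K(z)\le\Lambda\,k(|z|/\Lambda),\]
where $k\ge0$ is nonincreasing, $k\not\equiv0$, and $\int\min\{1,|z|^2\}k(|z|)\,dz<\infty$.

\item[(H2)] One of the following holds:
\begin{itemize}
\item[(a)] $r^4k(r)$ is nonincreasing for large $r$;
\item[(b)] $k(r)=\lambda r^{-3-2s}$ with $\lambda>0$ and $0<s<\frac12$.
\end{itemize}
\end{itemize}
Case (a) contains the kernels comparable to $|z|^{-3-2s}$ with $s\ge\frac12$, their truncations and tempered versions, and all bounded compactly supported even kernels that are bounded below near the origin.

We write $[g]=g(x)-g(y)$, and under a double integral $K$ stands for $K(x-y)$. The bilinear form of $L$ is
\[\E(g,\xi)=\frac12\iint[g][\xi]\,K\,dx\,dy.\]

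\begin{defi}\label{defi}
Let $f\in C^1(\R)$. A \emph{solution} of $Lu=f(u)$ in $\R^n$ is a bounded Lipschitz function $u$ such that $\E(u,\xi)=\int f(u)\xi$ for all Lipschitz $\xi$ with compact support. It is \emph{monotone} if it is strictly increasing in $x_n$. It is \emph{stable} if $\E(\xi,\xi)\ge\int f'(u)\xi^2$ for all such $\xi$.
\end{defi}

The main theorem reads as follows.

\begin{thm}\label{thm1}
Assume (H1)-(H2), and let $f\in C^1(\R)$. Then every monotone solution of \eqref{pb} is 1D, that is, it is a function of $x\cdot e$ for some $e\in\mathbb S^2$.
\end{thm}

For uniformly elliptic operators the Lipschitz bound is automatic, and every order is covered.

\begin{cor}\label{cor1}
Let $s\in(0,1)$ and $f\in C^1(\R)$. Let $K$ be even and measurable, with
\begin{equation}\label{L0}
\lambda|z|^{-n-2s}\le K(z)\le\Lambda|z|^{-n-2s},
\end{equation}
and let $n=3$. Then every bounded distributional solution of \eqref{pb} that is strictly increasing in $x_3$ is 1D.
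\end{cor}

The geometric counterpart of De Giorgi's conjecture is the Bernstein problem. For the kernel $|z|^{-3-2s}$ it was solved in $\R^3$ by Figalli and Valdinoci \cite{FV}, again through the monotonicity formula. We obtain it for anisotropic kernels, which need not be homogeneous.

\begin{thm}\label{thm2}
Let $0<s<\frac12$. Let $K\in C^2(\R^3\setminus\{0\})$ be even and satisfy \eqref{L0}, together with $|z|^j|D^jK(z)|\le\Lambda|z|^{-3-2s}$ for $j=1,2$. Let $g\in C^2(\R^2)$, and assume that $E=\{x_3<g(x')\}$ satisfies
\[{\rm PV}\int_{\R^3}(\chi_{E^c}-\chi_E)(y)\,K(x-y)\,dy=0\qquad\text{for all }x\in\partial E.\]
Then $g$ is affine.
\end{thm}

One step of the proof works in every dimension. It gives an analogue, for stable solutions, rough kernels and arbitrary $f$, of the theorem of \cite{DSV} on asymptotically flat solutions.

\begin{thm}\label{thm3}
Let $n\ge2$, $0<s<\frac12$, $f\in C^1(\R)$, and let $K$ be even and satisfy \eqref{L0}. Let $u$ be a stable solution in $\R^n$. Assume that for some $R_j\to\infty$ the functions $u(R_j\,\cdot)$ converge in $L^1_{\rm loc}$ to a nonconstant function of at most two variables. Then $u$ is 1D.
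\end{thm}

Our starting point is the idea of \cite{RS}: the quotient $\sigma=\partial_eu/\varphi$, where $\varphi=\partial_{x_n}u$, solves a nonlocal equation with weights $\varphi(x)\varphi(y)K(x-y)$. We test that equation with $\sigma_+\eta^2$. Then $\varphi$ drops out, no Harnack inequality is needed, and one is left with a bound on the interaction between the positive and negative parts of $\partial_eu$. Interaction terms of this kind go back to Savin and Valdinoci \cite{SV}. They were used to prove $BV$ estimates for smooth kernels in \cite{CSV,FS,CCS}.

In case (a) we conclude with a cutoff argument and an energy estimate, following the scheme of \cite{AC,AAC}. In case (b) the cutoff error grows like $R^{1-2s}$, and this scheme fails. The main new tool there is Lemma \ref{eps}: if the negative part of $\partial_eu$ is small in $L^1$ and the positive part is not, then $\partial_eu\ge0$ in a ball. As in the weak Harnack inequality of Cabr\'e and Cozzi \cite{CCo}, positivity is transmitted by the long jumps. The lemma takes the place of both the improvement of flatness and the density estimates.

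Theorems \ref{thm1} and \ref{thm3} and Corollary \ref{cor1} are proved in Section \ref{sec2}, apart from two propositions that occupy Sections \ref{sec3} and \ref{sec4}. Section \ref{sec5} deals with minimal graphs.

\section{Proof of the main result}\label{sec2}

Theorem \ref{thm1} rests on four propositions. We write $v=v_+-v_-$ with $v_\pm\ge0$. A bounded Lipschitz function $u$ has \emph{property} (S) if, for every unit vector $e$, the function $v=\partial_eu$ satisfies
\begin{equation}\tag{S}
\iint\eta^2(x)\,v_+(x)v_-(y)\,K\,dx\,dy\le\iint[\eta]^2\,v_+(x)v_+(y)\,K\,dx\,dy
\end{equation}
for all Lipschitz $\eta$ with compact support. Replacing $e$ by $-e$ exchanges $v_+$ and $v_-$.

\begin{prop}\label{Step1}
Assume (H1) in $\R^n$. Every solution that is monotone or stable has property (S). If $u$ is monotone, then the limits $u^\pm=\lim_{x_n\to\pm\infty}u$ are solutions in $\R^{n-1}$ for the kernel $\bar K(z')=\int K(z',t)\,dt$, and they have property (S) for this kernel.
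\end{prop}

The second proposition is a Liouville theorem under an energy bound. It requires that, for some $\gamma\in(0,1]$ and $r_0\ge0$,
\begin{equation}\label{decay}
r^{n+\gamma}k(r)\quad\text{is nonincreasing for }r>r_0.
\end{equation}
Here and below, $\sup_B$ is taken over all balls $B$ of radius $R$, and
\[D(R)=\sup_B\iint_{B\times\R^n}[u]^2\,k(|x-y|)\,dx\,dy.\]

\begin{prop}\label{Step2}
Let $n\ge2$, and assume (H1) and \eqref{decay}. Let $u$ be a solution with property (S) such that $D(R)\le CR^2\log R$ for $R\ge2$. Then $u$ is a monotone function of one variable, possibly constant.
\end{prop}

The third one supplies this bound in case (a).

\begin{prop}\label{Step3}
Assume (H1) and (H2a). Let $u$ be a monotone solution of \eqref{pb}, and suppose that each of $u^\pm$ is a monotone function of one variable, possibly constant. Then $D(R)\le CR^2\log R$ for $R\ge2$.
\end{prop}

For case (b) we use a scale-invariant class. Given $n\ge2$, $\alpha\in(0,1)$ and $A\ge1$, let $\cS$ be the set of all $w\in BV_{\rm loc}(\R^n)$ such that
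\begin{equation}\label{BV}
|w|\le A,\qquad|Dw|(B_r(x))\le Ar^{n-1}\quad\text{for all }x\in\R^n,\ r>0,
\end{equation}
and such that, for all unit vectors $e$ and all $\eta$ as above, the measure $\mu=\partial_ew$ satisfies
\begin{equation}\label{Smu}
\iint\eta^2(x)\,\frac{d\mu_+(x)\,d\mu_-(y)}{|x-y|^{n+\alpha}}\le A\iint[\eta]^2\,\frac{d\mu_+(x)\,d\mu_+(y)}{|x-y|^{n+\alpha}}.
\end{equation}
A \emph{blow-down} of $w$ is an $L^1_{\rm loc}$ limit of $w(R_j\,\cdot)$ with $R_j\to\infty$.

\begin{prop}\label{Step4}
The class $\cS$ is compact in $L^1_{\rm loc}$. A function $w\in\cS$ is 1D in each of the following cases.
\begin{itemize}
\item[(i)] Some blow-down of $w$ is nonconstant and depends on at most two variables.
\item[(ii)] $n=3$, one has $\partial_ew\ge0$ for some unit vector $e$, and there exist $a,b$ with $\operatorname{ess\,inf}w<a<b<\operatorname{ess\,sup}w$ such that
\begin{equation}\label{gap}
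\sup_B\bigl|\{a\le w\le b\}\cap B\bigr|=o(R^3)\quad\text{as }R\to\infty.
\end{equation}
\end{itemize}
\end{prop}

We begin with the quotient argument.

\begin{proof}[Proof of Proposition \ref{Step1}]
We work with the difference quotients
\[v=\frac{u(\cdot+he)-u}h,\qquad\varphi=\frac{u(\cdot+he_n)-u}h,\qquad h>0.\]
They are Lipschitz and bounded uniformly in $h$. They solve $Lv=c_1v$ and $L\varphi=c_2\varphi$, where $c_1,c_2\to f'(u)$ uniformly as $h\to0$. We shall use the following identity, valid for any function $\sigma$:
\begin{equation}\label{alg}
\begin{split}
[\sigma][\sigma_+\eta^2]={}&[\sigma_+\eta]^2-[\eta]^2\sigma_+(x)\sigma_+(y)\\
&+\eta^2(x)\sigma_+(x)\sigma_-(y)+\eta^2(y)\sigma_+(y)\sigma_-(x).
\end{split}
\end{equation}

Let $u$ be monotone. Then $\varphi>0$, and $\sigma=v/\varphi$ is locally Lipschitz. For $\psi$ Lipschitz with compact support, test the equation for $v$ with $\varphi\psi$, test the equation for $\varphi$ with $v\psi$, and subtract. This gives
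\[\frac12\iint[\sigma][\psi]\,\varphi(x)\varphi(y)\,K=\int(c_1-c_2)\,v\varphi\psi.\]
Take $\psi=\sigma_+\eta^2$, use \eqref{alg}, and discard the square $[\sigma_+\eta]^2$. We get
\begin{equation}\label{Sh}
\iint\eta^2(x)v_+(x)v_-(y)K\le\frac12\iint[\eta]^2v_+(x)v_+(y)K+\eps_h\int\eta^2,
\end{equation}
where $\eps_h\to0$ as $h\to0$. If instead $u$ is stable, test the equation for $v$ with $v_+\eta^2$ and use \eqref{alg} with $\sigma=v$. Since $\E(v_+\eta,v_+\eta)\ge\int f'(u)v_+^2\eta^2$, we obtain \eqref{Sh} again. Now let $h\to0$, using Fatou's lemma on the left and dominated convergence on the right. This proves (S), with an extra factor $\frac12$ on the right.

Let $u$ be monotone. Its vertical translates satisfy \eqref{Sh} with the same $\eps_h$, and converge locally uniformly to $u^\pm$. Hence $u^\pm$, viewed as functions on $\R^n$, are solutions and satisfy \eqref{Sh}. They therefore satisfy (S) with the factor $\frac12$. By Fubini's theorem, they solve the equation in $\R^{n-1}$ with kernel $\bar K$. Finally, take
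\[\eta(x)=T^{-1/2}\eta_0(x')\chi(x_n/T),\qquad\chi\in C_c^\infty(\R),\quad\int\chi^2=1.\]
Then
\[T[\eta]^2\le2[\eta_0]^2\chi^2(x_n/T)+2\eta_0^2(y')[\chi(\cdot/T)]^2.\]
The last term contributes at most $C\int\min\{1,z_n^2/T^2\}K(z)\,dz$, which tends to $0$ as $T\to\infty$. What remains is (S) for $\bar K$ and $\eta_0$.
\end{proof}

Since $K$ is rough, we cannot integrate by parts on the right-hand side of (S). The next lemma controls that side by the energy nevertheless. For $v=\partial_eu$, set
\[m(R)=\sup_B\int_B|v|,\qquad I(R)=\sup_B\iint_{B\times\R^n}|v(x)||v(y)|\min\Bigl\{1,\frac{|x-y|^2}{R^2}\Bigr\}K.\]

\begin{lem}\label{key}
Assume (H1) and \eqref{decay}, and let $u$ have property (S). There is a constant $C=C(n,\Lambda,\gamma)$ such that
\[I(R)+k(R)\,m(R)^2\le CR^{-2}D(R)\qquad\text{for all }R>Cr_0.\]
\end{lem}

\begin{proof}
We may take $k$ right-continuous, so that $k(t)=\nu((t,\infty))$ for a measure $\nu$ on $(0,\infty)$. Put
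\[P=|v(x)||v(y)|,\qquad\Gamma=v_+(x)v_-(y)+v_-(x)v_+(y),\]
\[\langle F\rangle_{B,\rho}=\iint_{\{x\in B,\ |x-y|<\rho\}}F\,dx\,dy,\qquad G(R)=\sup_B\int\langle\Gamma\rangle_{B,\rho}\,d\nu(\rho).\]
Note that $\int\langle F\rangle_{B,\rho}\,d\nu(\rho)=\iint_{B\times\R^n}F\,k(|x-y|)$. Apply (S) for $\pm e$, with $\eta=1$ on $B$, $\eta=0$ outside $2B$, and $|\nabla\eta|\le1/R$. Since $v$ is bounded, we find
\begin{equation}\label{GI}
G(R)\le CI(R)<\infty.
\end{equation}

Let $B^*=(\Lambda+4)B$. We claim that
\begin{equation}\label{cubes}
\langle P\rangle_{B,\rho}\le C\Bigl(\frac\rho r\Bigr)^n\bigl\langle\Gamma+r^{-2}[u]^2\bigr\rangle_{B^*,r}\qquad\text{if }r\le R\text{ and }r\le\rho\le\Lambda R.
\end{equation}
Tile $\R^n$ by cubes $Q$ of diameter $r/2$, and let $B_Q$ be the concentric ball of radius $r/2$. Choose $0\le\psi_Q\le1$, equal to $1$ on $Q$ and to $0$ outside $B_Q$, with $|\nabla\psi_Q|\le4/r$. The numbers $a_\pm=\int v_\pm\psi_Q$ satisfy
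\[\Bigl(\int_Q|v|\Bigr)^2\le4a_+a_-+(a_+-a_-)^2\le C\iint_{B_Q\times B_Q}\bigl(\Gamma+r^{-2}[u]^2\bigr).\]
Here we used that $a_+-a_-=-\int(u-c)\,\partial_e\psi_Q$, where $c$ is the mean of $u$ over $B_Q$. Each cube is within distance $\rho$ of at most $C(\rho/r)^n$ others. Hence $\langle P\rangle_{B,\rho}\le C(\rho/r)^n\sum_Q(\int_Q|v|)^2$, where the sum runs over cubes with $B_Q\subset B^*$. This proves \eqref{cubes}.

Now let $r=\eps R>r_0$ with $\eps$ small, and set $X=G(R)+r^{-2}D(R)$. We have $k(|z|)\ge k(r)$ for $|z|<r$, and $B^*$ is covered by $C$ balls of radius $R$. So \eqref{cubes} gives
\begin{equation}\label{large}
k(r)\,m(R)^2\le C\eps^{-n}X,\qquad k(r)\langle P\rangle_{B,\rho}\le C(\rho/r)^nX\quad\text{for all }\rho\ge r.
\end{equation}
The first bound is the case $\rho=2R$. For $\rho>\Lambda R$, the second follows from the first, since $\langle P\rangle_{B,\rho}\le C(\rho/R)^nm(R)^2$. By \eqref{decay} we get $k(R)m(R)^2\le C\eps^\gamma X$.

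By (H1), the integral that defines $I(R)$ is at most
\[C\int\min\{1,\rho^2/R^2\}\,\langle P\rangle_{B,\Lambda\rho}\,d\nu(\rho).\]
For $\rho\le r$ we use \eqref{cubes} with $(\rho,\Lambda\rho)$ in place of $(r,\rho)$. This range contributes at most $C\eps^2G(R)+CR^{-2}D(R)=C\eps^2X$. The range $\rho>r$ is $\nu$-null if $k(r)=0$. Otherwise, by \eqref{large}, an integration by parts and \eqref{decay}, it contributes at most
\begin{align*}
\frac{CX}{k(r)}\int_{(r,\infty)}\min\Bigl\{1,\frac{\rho^2}{R^2}\Bigr\}\frac{\rho^n}{r^n}\,d\nu
&\le CX\Bigl(\eps^2+\int_1^\infty\frac{\min\{1,\eps^2t^2\}}{t^{1+\gamma}}\,dt\Bigr)\\
&\le C\eps^\gamma X.
\end{align*}
Altogether,
\[I(R)+k(R)m(R)^2\le C\eps^\gamma G(R)+C\eps^{\gamma-2}R^{-2}D(R).\]
By \eqref{GI}, the first term on the right is absorbed if $\eps$ is fixed small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Step2}]
Fix $e$ and let $v=\partial_eu$. We use a cutoff adapted to the growth $R^2\log R$; compare \cite{Mo}. Let $\eta_j(x)=\min\{1,(2-2^{-j}|x|)_+\}$ and
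\[b_{ij}=\iint|v(x)||v(y)|\,\bigl|[\eta_i][\eta_j]\bigr|\,K.\]
We claim that, for all large $i,j$,
\begin{equation}\label{bij}
b_{ij}\le C\,2^{-|i-j|}\sqrt{ij}.
\end{equation}
By Lemma \ref{key} we have $b_{jj}\le Cj$. Hence \eqref{bij} holds for bounded $|i-j|$, by the Cauchy--Schwarz inequality. If $j-i$ is large, the integrand vanishes unless one point lies in $B_{2^{i+1}}$ and the other lies outside $B_{2^j}$. With $\rho_l=2^{l-1}/\Lambda$, we get from \eqref{decay} and Lemma \ref{key}
\begin{align*}
b_{ij}&\le C\sum_{l\ge j}k(\rho_l)\,m(2^i)\,m(\rho_l)\\
&\le C\sum_{l\ge j}2^{-(l-i)}\bigl(k(2^i)m(2^i)^2\bigr)^{1/2}\bigl(k(\rho_l)m(\rho_l)^2\bigr)^{1/2}
\le C\sum_{l\ge j}2^{-(l-i)}\sqrt{il}.
\end{align*}
This proves \eqref{bij}.

Take $\eta=H^{-1}\sum_{j=J}^{J'}\eta_j/j$, where $H=\sum_{j=J}^{J'}1/j$. Then $\eta=1$ on $B_{2^J}$, and by \eqref{bij} the right-hand side of (S) is at most $C/H$. Letting $J'\to\infty$ and then $J\to\infty$, we find
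\begin{equation}\label{zero}
v_+(x)\,v_-(y)\,K(x-y)=0\quad\text{a.e.}
\end{equation}

We deduce that $v$ does not change sign. Suppose that the essential supports $Z_\pm$ of $v_\pm$ are both nonempty, and fix $r_1>0$ with $k(r_1)>0$. By \eqref{zero}, $\operatorname{dist}(Z_+,Z_-)\ge r_1$. Pick $p\in\partial Z_+$. In $B_{r_1/2}(p)$ the function $K*v_-$ is continuous, and it vanishes a.e.\ on $\{v>0\}$. Hence it vanishes at $p$. On the open set $U=B_{r_1/2}(p)\setminus Z_+$ we have $v=0$. Since $Lv=f'(u)v$ in the sense of distributions,
\[K*v_-=K*v_+\ge k(r_1)\int_{B_{r_1/2}(p)}v_+>0\quad\text{a.e.\ in }U.\]
As $p\in\overline U$, this is a contradiction.

Thus the closed convex cone $\mathcal C=\{e\in\R^n:\partial_eu\ge0\}$ satisfies $\mathcal C\cup(-\mathcal C)=\R^n$. It is therefore a half-space or all of $\R^n$, and the proposition follows.
\end{proof}

Lemma \ref{key} also yields the $BV$ estimate needed in case (b).

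\begin{lem}\label{inS}
Let $K$ satisfy \eqref{L0} with $\alpha=2s<1$, and let $u$ have property (S). Then $u\in\cS$ for some $A$.
\end{lem}

\begin{proof}
Inequality \eqref{Smu} follows from (S) and \eqref{L0}. Let $M=\sup_B\int_B|\nabla u|$. For $|z|\le R$ we have $\int_B|u(x+z)-u(x)|\,dx\le C|z|M$. Since $u$ is bounded and $\alpha<1$, this gives $D(R)\le CR^{1-\alpha}M+CR^{n-\alpha}$. Apply Lemma \ref{key}, with $r_0=0$, to each coordinate direction. We get $M^2\le CR^{n-1}M+CR^{2n-2}$ for all $R>0$, which implies \eqref{BV}.
\end{proof}

We also need the H\"older estimate of \cite{Sil,CaS}. If $K$ is even and satisfies \eqref{L0}, there are $\beta>0$ and $C$, depending only on $n,s,\lambda,\Lambda$, such that
\begin{equation}\label{holder}
\|w\|_{C^\beta(B_{1/2})}\le C\bigl(\|w\|_{L^\infty(\R^n)}+\|Lw\|_{L^\infty(\R^n)}\bigr).
\end{equation}
By mollification, it applies to bounded distributional solutions. By scaling, it shows that bounded solutions of $Lw=0$ in $\R^n$ are constant.

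\begin{proof}[Proofs of Theorems \ref{thm1} and \ref{thm3} and of Corollary \ref{cor1}]
Let $u$ be as in Theorem \ref{thm1}. It has property (S) by Proposition \ref{Step1}.

Assume (H2a). The kernel $\bar K$ satisfies (H1) in $\R^2$ with
\[\bar k(r)=r\int_\R k\bigl(r\sqrt{1+t^2}\bigr)\,dt,\]
and $r^3\bar k(r)$ is nonincreasing for large $r$. In the plane, every bounded Lipschitz function satisfies $D(R)\le CR^2$. So Propositions \ref{Step1} and \ref{Step2} show that $u^\pm$ are monotone functions of one variable. Proposition \ref{Step3} then allows us to apply Proposition \ref{Step2} to $u$, and $u$ is 1D.

Assume (H2b). Then $u\in\cS$ by Lemma \ref{inS}, and by Proposition \ref{Step4}(ii) it suffices to check \eqref{gap}. Since $u$ is not constant, $Lu\not\equiv0$. Hence there is an interval $[a,b]\subset(\inf u,\sup u)$, with $a<b$, on which $f$ has no zero. Suppose that \eqref{gap} fails. Then there are points $x_j$ and radii $R_j\to\infty$ such that $u_j=u(x_j+R_j\,\cdot)$ converges a.e.\ to a function $w$ with $|\{a\le w\le b\}|>0$. The rescaled equation gives $\int f(u_j)\xi=O(R_j^{-2s})$ for each $\xi\in C_c^\infty(\R^3)$. Thus $f(w)=0$ a.e., a contradiction. This proves Theorem \ref{thm1}.

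Theorem \ref{thm3} follows from Proposition \ref{Step1}, Lemma \ref{inS} and Proposition \ref{Step4}(i).

For Corollary \ref{cor1} we only have to show that $u$ is Lipschitz. By \eqref{holder}, $u\in C^\beta(\R^3)$. If $u\in C^\theta(\R^3)$ with $\theta<1$, then \eqref{holder} applies, uniformly in $h$, to $|h|^{-\theta}(u(\cdot+h)-u)$. By \cite[Lemma 5.6]{CaC}, finitely many such steps give the Lipschitz bound.
\end{proof}

\begin{remark}
The two cases of (H2) do not exhaust the kernels allowed by (H1). For instance, our proof says nothing about tails of the form $|z|^{-4}\log|z|$.
\end{remark}

\section{A Liouville theorem for slowly decaying kernels}\label{sec3}

Here we prove Proposition \ref{Step4}. The class $\cS$ is invariant under the maps $w\mapsto w(x_0+R\,\cdot)$. Summing \eqref{BV} over dyadic annuli, we get for $w\in\cS$ and all $x$, $\rho$
\begin{equation}\label{pot}
\int_{B_\rho(x)}\frac{d|Dw|(y)}{|x-y|^{n+\alpha-2}}\le C\rho^{1-\alpha},\qquad
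\int_{\R^n\setminus B_\rho(x)}\frac{d|Dw|(y)}{|x-y|^{n+\alpha}}\le C\rho^{-1-\alpha}.
\end{equation}

\begin{lem}\label{compact}
Every sequence in $\cS$ has a subsequence $w_j$ that converges in $L^1_{\rm loc}$ to some $w\in\cS$. Moreover, $(\partial_ew_j)_\pm\rightharpoonup(\partial_ew)_\pm$ as Radon measures, for every $e$.
\end{lem}

\begin{proof}
By \eqref{BV}, a subsequence converges to a function $w$ that satisfies \eqref{BV}. Fix $e$, and let $\mu^\pm$ be the weak limits of $(\partial_ew_j)_\pm$ along a further subsequence. Then $\partial_ew=\mu^+-\mu^-$. The left-hand side of \eqref{Smu} is lower semicontinuous. The right-hand side converges, because by \eqref{pot} the regions $|x-y|<\rho$ and $|x-y|>1/\rho$ contribute uniformly little when $\rho$ is small. So \eqref{Smu} holds for the pair $\mu^\pm$, with finite right-hand side.

Let $\omega=\mu^+\wedge\mu^-$, and let $Q_0$ be a half-open unit cube. Split $Q_0$ into $N^n$ equal cubes $Q$. Then
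\[\infty>\iint_{Q_0\times Q_0}\frac{d\omega(x)\,d\omega(y)}{|x-y|^{n+\alpha}}\ge cN^{n+\alpha}\sum_Q\omega(Q)^2\ge cN^\alpha\omega(Q_0)^2.\]
Letting $N\to\infty$ gives $\omega=0$. Hence $\mu^\pm=(\partial_ew)_\pm$, and both assertions follow.
\end{proof}

\begin{lem}\label{twoD}
If $w\in\cS$ depends on at most two variables, then it is a monotone function of one variable, possibly constant.
\end{lem}

\begin{proof}
Write $(\partial_ew)_\pm$ as the product of a measure $\bar\mu_\pm$ on $\R^2$ with Lebesgue measure on $\R^{n-2}$. Fix a disk $U\subset\R^2$, and let $\eta$ be a standard cutoff between $B_R$ and $B_{2R}$. For large $R$, the left-hand side of \eqref{Smu} is at least $c_UR^{n-2}\bar\mu_+(U)\bar\mu_-(U)$, with $c_U>0$. By \eqref{BV} and \eqref{pot}, the right-hand side is at most $CR^{n-2-\alpha}$. Hence $\bar\mu_+(U)\bar\mu_-(U)=0$ for every disk $U$. So each directional derivative has a sign, and we conclude as in the proof of Proposition \ref{Step2}.
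\end{proof}

The next lemma turns approximate monotonicity into exact monotonicity.

\begin{lem}\label{eps}
Given $\delta>0$ and $R\ge1$, there is $\eps=\eps(n,\alpha,A,\delta,R)>0$ with the following property. If $w\in\cS$, $|e|=1$, and $\mu=\partial_ew$ satisfies
\[\mu_+(B_R)\ge\delta,\qquad\int_{\R^n}\frac{d\mu_-(y)}{(1+|y|)^{n+\alpha}}\le\eps,\]
then $\mu\ge0$ in $B_R$.
\end{lem}

\begin{proof}
Constants may depend on $n,\alpha,A,\delta,R$. Fix $x_0\in B_R$. For $0<r\le1$, put
\[q(r)=\mu_-(B_r(x_0)),\qquad T(r)=\int_{\R^n\setminus B_r(x_0)}\frac{d\mu_-(y)}{|y-x_0|^{n+\alpha}}.\]
Then $q(1)+T(1)\le\eps_1:=C\eps$.

Let $\theta=\frac{1-\alpha}{n-1}$. For every $x$ we have
\[\int_{B_r(x_0)}\frac{d\mu_-(y)}{|x-y|^{n+\alpha-2}}\le Cq(r)^\theta.\]
To see this, split the integral at $|x-y|=q(r)^{1/(n-1)}$. Use \eqref{pot} on the inner part and the total mass on the outer part.

Apply \eqref{Smu} for the direction $-e$, with $\eta=1$ on $B_{r/2}(x_0)$, $\eta=0$ outside $B_{3r/4}(x_0)$, $0\le\eta\le1$ and $|\nabla\eta|\le4/r$. The left-hand side is at least $\delta(2R+1)^{-n-\alpha}q(r/2)$. On the right, the pairs with both points in $B_r(x_0)$ contribute at most $Cr^{-2}q(r)^{1+\theta}$. The other pairs contribute at most $Cq(r)T(r)$. Hence
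\begin{equation}\label{iter}
q(r/2)\le Cq(r)\bigl(r^{-2}q(r)^\theta+T(r)\bigr).
\end{equation}

Fix $N\ge\max\{2/\theta,\,n+2\}$. We show by induction that $q(2^{-j})\le\eps_12^{-Nj}$. If this holds up to the index $j$, then $4^jq(2^{-j})^\theta\le\eps_1^\theta$, and
\[T(2^{-j})\le T(1)+\sum_{i<j}2^{(i+1)(n+\alpha)}q(2^{-i})\le C\eps_1.\]
By \eqref{iter},
\[q(2^{-j-1})\le C(\eps_1^\theta+\eps_1)\,q(2^{-j})\le2^{-N}q(2^{-j}),\]
provided $\eps$ is small. This completes the induction.

Thus $\mu_-(B_r(x_0))\le Cr^N$ for all $x_0\in B_R$ and $r\le1$. The ball $B_R$ is covered by $Cr^{-n}$ such balls, and $N>n$. Therefore $\mu_-(B_R)=0$.
\end{proof}

Lemmas \ref{compact} and \ref{eps}, together with the tail bound in \eqref{pot}, have the following consequence.
\begin{itemize}
\item[(P)] Let $w_j\to w$ in $\cS$, with $\partial_ew\ge0$ and $\partial_ew\not\equiv0$. Then, for every $R$, we have $\partial_ew_j\ge0$ in $B_R$ for all large $j$.
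\end{itemize}

\begin{proof}[Proof of Proposition \ref{Step4}]
Compactness was shown in Lemma \ref{compact}.

(i) By Lemma \ref{twoD}, the given blow-down is a nonconstant nondecreasing function of $x\cdot e_*$, for some $e_*$. Let $e\cdot e_*>0$. By (P), $\partial_ew\ge0$ in $B_{R_j}$ for all large $j$, hence in $\R^n$. By continuity in $e$, we get $\partial_ew=0$ for all $e\perp e_*$.

(ii) Suppose that $w$ is not 1D. The set $\{e\in\mathbb S^2:\partial_ew\ge0\}$ is closed and nonempty, and it is not all of $\mathbb S^2$. From now on, $e$ is one of its boundary points. Put
\[\Theta(x,R)=R^{-2}\,\partial_ew(B_R(x))\ge0.\]

\smallskip\noindent
\emph{Step 1: $\Theta(0,R)\to0$ as $R\to\infty$, and every blow-down is constant.}
This is a version of De Giorgi's alternative for blow-downs of graphs; compare \cite{FV}. Suppose that $\Theta(0,R_j)\ge2\delta>0$ with $R_j\to\infty$, and let $w_j=w(R_j\,\cdot)$. For any unit vector $e'$,
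\[(\partial_{e'}w_j)_-\le|e'-e|\,|Dw_j|,\qquad(\partial_{e'}w_j)_+(B_1)\ge2\delta-A|e'-e|.\]
Hence Lemma \ref{eps} applies for all $j$ and all $e'$ in a fixed neighborhood of $e$. It gives $\partial_{e'}w\ge0$ in every $B_{R_j}$, against the choice of $e$. So $\Theta(0,R)\to0$, and every blow-down is invariant in the direction $e$. By (i), every blow-down is constant.

\smallskip\noindent
\emph{Step 2: there are points $x_j=h_je$, with $h_j\to+\infty$, such that}
\begin{equation}\label{good}
\sup_{R>0}\Theta(x_j,R)\to0.
\end{equation}
\emph{The same holds with $h_j\to-\infty$.}
Since $|w|\le A$, the measure $\partial_ew$ gives mass at most $2\pi AR^2$ to the infinite cylinder of radius $R$ around $\R e$. By Fubini's theorem,
\[\int_\R\Theta(he,R)\,dh\le4\pi AR.\]
Fix $\tau\in(0,1)$, let $H$ be large, and sum over all $R=2^i\le2\tau H$, $i\in\mathbb Z$. We find $h\in[H,2H]$ such that $\Theta(he,2^i)\le C\tau$ for all these $i$. Hence $\Theta(he,R)\le C\tau$ for all $R\le\tau H$. For $R\ge\tau H$ we have $B_R(he)\subset B_{3R/\tau}$, and so
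\[\Theta(he,R)\le9\tau^{-2}\,\Theta(0,3R/\tau)\le\tau\]
when $H$ is large, by Step 1. Letting $\tau\to0$ proves \eqref{good}. The argument for $h\in[-2H,-H]$ is identical.

\smallskip
Given $a'<b'$, we call a ball \emph{balanced} if each of the sets $\{w<a'\}$ and $\{w>b'\}$ fills at least $\frac1{12}$ of it.

\smallskip\noindent
\emph{Step 3: fix $a'<b'$ and a sequence as in \eqref{good}. For large $j$, no ball centered at $x_j$ is balanced.}
We first show that, for large $j$ and every $R>0$,
\begin{equation}\label{up}
B_R(x_j)\text{ balanced}\quad\Longrightarrow\quad B_{10R}(x_j)\text{ balanced}.
\end{equation}
If not, \eqref{up} fails along a subsequence, at some radii $R_j$. We may assume that $w_j=w(x_j+R_j\,\cdot)$ converges in $\cS$. The limit is nonconstant, because $B_1$ is balanced for $w_j$. It is invariant in the direction $e$, by \eqref{good}. By Lemma \ref{twoD}, it is a nondecreasing function of $x\cdot e_*$ for some $e_*$.

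Choose an orthonormal basis whose three vectors have positive scalar product with $e_*$, and let $O$ be the octant that they span. By (P), for large $j$ the function $w_j$ is nondecreasing in $B_{10}$ in every direction of $O$. Let $p\in B_1$ be a Lebesgue point with $w_j(p)>b'$. Then $w_j>b'$ a.e.\ in $p+(O\cap B_9)$. This set fills the fraction $\frac18(\frac9{10})^3>\frac1{12}$ of $B_{10}$. The same reasoning with $-O$ applies to $\{w_j<a'\}$. So $B_{10}$ is balanced for $w_j$, a contradiction.

Now let $j$ be large and suppose that $B_R(x_j)$ is balanced. By \eqref{up}, all the balls $B_{10^iR}(x_j)$, $i\ge0$, are balanced. Blow-downs do not depend on the center, so $w$ has a nonconstant blow-down. This contradicts Step 1.

\smallskip\noindent
\emph{Step 4: conclusion.}
The monotone limits $w^\pm=\lim_{h\to\pm\infty}w(\cdot+he)$ belong to $\cS$ and are invariant in the direction $e$. By Lemma \ref{twoD}, they are monotone functions of one variable.

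Suppose that $w^+$ is not constant, and take $a'<b'$ strictly between its extreme values. For a fixed large $R$, each of $\{w^+<a'\}$ and $\{w^+>b'\}$ fills more than a third of $B_R$. If $h_j\to+\infty$, then $B_R(x_j)$ is balanced for all large $j$, against Step 3. So $w^+$ is constant, and likewise $w^-$. It follows that
\[w^-=\operatorname{ess\,inf}w<a<b<\operatorname{ess\,sup}w=w^+.\]

We now take $(a',b')=(a,b)$. By \eqref{gap}, there is $R_1$ such that $\{a\le w\le b\}$ fills at most a quarter of any ball of radius $R\ge R_1$. Let the constant $t$ be a blow-down of $w$. Then $t<b$ or $t>a$.

Suppose that $t<b$, and take $h_j\to+\infty$. Let $p_j(R)$ be the fraction of $B_R(x_j)$ filled by $\{w>b\}$. It is continuous in $R$. Since $w^+>b$, we have $p_j(R_1)>\frac12$ for large $j$. Since $t<b$, we have $\liminf_{R\to\infty}p_j(R)=0$ for each $j$. So $p_j(R)=\frac12$ for some $R\ge R_1$, and then $\{w<a\}$ fills at least a quarter of $B_R(x_j)$. This ball is balanced, against Step 3. If $t>a$, we argue in the same way with $h_j\to-\infty$ and the set $\{w<a\}$.
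\end{proof}

\section{The energy estimate}\label{sec4}

Here we prove Proposition \ref{Step3} by the sliding method of \cite{AC}. Sliding the truncations of $u$ as well will locate the minimum of the potential, so that no Modica-type estimate is needed.

Let $W'=-f$. Given a ball $B$ of radius $R\ge2$, take $0\le\eta\le1$ with $\eta=1$ on $B$, $\eta=0$ outside $2B$, and $|\nabla\eta|\le1/R$. Define
\[\Phi(w)=\frac18\iint\bigl(\eta(x)+\eta(y)\bigr)[w]^2K+\int\eta\,W(w).\]
All constants below are independent of $B$.

\begin{lem}\label{slide}
Assume (H1) and (H2a). Let $u$ be a solution of \eqref{pb} with $\partial_eu\ge0$, and let $u^t=u(\cdot+te)$ for $t\in[-\infty,+\infty]$. Then, for all $t_1<t_2$ and $\tau\in\R$,
\begin{gather}
\Phi\bigl(\min\{u^{t_2},\tau\}\bigr)\ge\Phi\bigl(\min\{u^{t_1},\tau\}\bigr)-CR^2\log R,\label{sl1}\\
\bigl|\Phi(u^{t_2})-\Phi(u^{t_1})\bigr|\le CR^2\log R.\label{sl2}
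\end{gather}
\end{lem}

\begin{proof}
We may assume $|\tau|\le\|u\|_{L^\infty}$. For $h>0$, put $w=\min\{u^t,\tau\}$ and $d=\min\{u^{t+h},\tau\}-w$. Then $0\le d\le Ch$, and $d=0$ on $\{u^t\ge\tau\}$. The nonnegative functions $(u^t-\tau)_+$ and $\eta d$ have zero product, so $\E((u^t-\tau)_+,\eta d)\le0$. Hence
\[\E(w,\eta d)\ge\E(u^t,\eta d)=\int f(w)\,\eta d.\]
We also have
\begin{gather*}
[w+d]^2-[w]^2\ge2[w][d],\qquad W(w+d)-W(w)\ge-f(w)d-Cd^2,\\
\bigl(\eta(x)+\eta(y)\bigr)[d]=2[\eta d]-[\eta]\bigl(d(x)+d(y)\bigr).
\end{gather*}
Combining these with $|[w]|\le C\min\{1,|x-y|\}$, we find
\[\Phi(w+d)-\Phi(w)\ge-C\iint\bigl|[\eta]\bigr|\min\{1,|x-y|\}\bigl(d(x)+d(y)\bigr)K-Ch\int\eta d.\]

For finite $t_1,t_2$, add these inequalities over a partition of $[t_1,t_2]$ with mesh $h$. At each point the increments $d$ add up to at most $2\|u\|_{L^\infty}$. As $h\to0$, the total error is therefore at most
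\[C\iint\bigl|[\eta]\bigr|\min\{1,|x-y|\}K\le CR^2\int\min\{|z|,R\}\min\{1,|z|\}K(z)\,dz.\]
By (H2a), $K(z)\le C|z|^{-4}$ for $|z|\ge1$, so the right-hand side is at most $CR^2\log R$. This proves \eqref{sl1}. Infinite values of $t_1,t_2$ follow by dominated convergence.

Taking $\tau=\|u\|_{L^\infty}$ gives one half of \eqref{sl2}. For the other half, apply the same result to $-u$ and the direction $-e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Step3}]
We write $\approx$ for equality up to $O(R^2\log R)$. By \eqref{sl2}, $\Phi(u)\approx\Phi(u^+)\approx\Phi(u^-)$. Each of $u^\pm$ is a solution that is a monotone function of one variable, so Lemma \ref{slide} applies to it too. It gives $\Phi(u^\pm)\approx W(c)\int\eta$, both for $c=\inf u^\pm$ and for $c=\sup u^\pm$. Since $\int\eta\ge|B|$, letting $R\to\infty$ shows that $W$ takes the same value $W_0$ at these four numbers. Moreover,
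\begin{equation}\label{Phi}
\Phi(u)\approx\Phi(u^-)\approx W_0\int\eta.
\end{equation}

We claim that $W\ge W_0$ on the range of $u$. A number $\tau$ in this range lies in one of the intervals
\[[\inf u^-,\sup u^-],\qquad[\inf u^+,\sup u^+],\qquad[\sup u^-,\inf u^+].\]
Apply \eqref{sl1} with $t_1=-\infty$ and $t_2=+\infty$, to $u^-$, to $u^+$ or to $u$, respectively. In each case we obtain
\[W(\tau)\int\eta\ge W_0\int\eta-CR^2\log R.\]
The claim follows by letting $R\to\infty$.

Now \eqref{Phi} gives $\iint\eta(x)[u]^2K\le CR^2\log R$, and so $D(R)\le CR^2\log R$.
\end{proof}

\section{Nonlocal minimal graphs}\label{sec5}

It remains to check that Proposition \ref{Step4} applies to subgraphs. We use two known results, under the hypotheses of Theorem \ref{thm2}. By Cabr\'e \cite{Cabre}, a subgraph with zero nonlocal mean curvature minimizes the $K$-perimeter in every ball. By Cinti, Serra and Valdinoci \cite{CSV}, such a minimizer satisfies
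\begin{equation}\label{per}
{\rm Per}\bigl(E;B_r(x)\bigr)\le Cr^2\qquad\text{for all }x\in\R^3,\ r>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\alpha=2s$ and
\[F(z',t)=\int_{-\infty}^tK(z',\tau)\,d\tau-\int_t^\infty K(z',\tau)\,d\tau.\]
Then $F$ is odd, $\partial_tF=2K$, and $|F|\le C|z'|^{-2-\alpha}$. Integrating first in $y_3$, the equation becomes ${\rm PV}\int_{\R^2}F(x'-y',[g])\,dy'=0$, with locally uniform convergence because $g\in C^2$. Hence
\begin{equation}\label{weak}
\iint_{\R^2\times\R^2}F(x'-y',[g])\,[\psi]\,dx'\,dy'=0
\end{equation}
for all Lipschitz $\psi$ with compact support.

Fix a unit vector $e=(e',e_3)$. The set $E-he$ is the subgraph of $g_h=g(\cdot+he')-he_3$, which also satisfies \eqref{weak}. Moreover,
\[\frac{g_h-g}h\to\sigma:=e'\cdot\nabla g-e_3\quad\text{in }C^1_{\rm loc}.\]
Subtract the two identities, divide by $h$, and let $h\to0$. On bounded sets the integrand is dominated by $C|x'-y'|^{-1-\alpha}$. For $x'\in\operatorname{supp}\psi$ and large $\rho$, the region $|y'|>\rho$ contributes at most
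\[C\rho^{-1-\alpha}+\frac Ch\int_{(E\triangle(E-he))\setminus B_\rho}\frac{dy}{|y|^{3+\alpha}}\le C\rho^{-1-\alpha},\]
by \eqref{per}. Writing $x=(x',g(x'))$ and $y=(y',g(y'))$, we conclude that
\[\iint_{\R^2\times\R^2}[\sigma][\psi]\,K(x-y)\,dx'\,dy'=0.\]
This is the equation for the quotient of the normal components of the translations $e$ and $e_3$.

The measure $\partial_e\chi_E$ is the lift of $\sigma\,dx'$ to the graph. Take $\psi=\sigma_+\eta^2$, with $\eta$ evaluated on the graph, and use \eqref{alg} and \eqref{L0}. This gives \eqref{Smu} for $w=\chi_E$. Together with \eqref{per}, it shows that $\chi_E\in\cS$. The function $\chi_E$ is monotone in $x_3$, and \eqref{gap} holds trivially with $[a,b]=[\frac13,\frac23]$. By Proposition \ref{Step4}(ii) and Lemma \ref{twoD}, $E$ is a half-space.
\end{proof}

\end{document}
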